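\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{known}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{definitionn}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Stable Type-II singularities of the Ricci flow in dimension four}
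\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an open set of Riemannian metrics on a closed four-manifold whose Ricci flows develop a Type-II singularity. No symmetry is assumed. Thus Type-II singularities cannot in general be removed by perturbing the initial metric. At the parabolic scale the solutions converge to a $\Z_9$-quotient of the Feldman--Ilmanen--Knopf soliton. At each of its two orbifold points a Ricci-flat ALE space shrinks at a faster rate, and the curvature blows up like $(T-t)^{-2+1/\sqrt2+o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $g(t)$ solve the Ricci flow equation $\partial_tg=-2\Ric_{g(t)}$ on a closed manifold $M$, with maximal time of existence $T<\infty$. Following Hamilton \cite{Ham95}, the singularity is called
\begin{align*}
\emph{Type-I}&\quad\text{if}\quad\limsup_{t\nearrow T}\,(T-t)\sup_M|\Rm_{g(t)}|<\infty,\\
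\emph{Type-II}&\quad\text{if}\quad\limsup_{t\nearrow T}\,(T-t)\sup_M|\Rm_{g(t)}|=\infty.
\end{align*}
Type-I singularities are modelled on smooth shrinking solitons \cite{Nab10,EMT11}. It is therefore a basic question whether the Type-II case can be avoided by a small perturbation of the initial metric.

The first Type-II solutions in dimension at least three were found by Gu and Zhu \cite{GZ08}, at the threshold between neckpinches and round points. The degenerate neckpinches of Angenent, Isenberg and Knopf \cite{AIK15} arise from data of positive codimension, and in dimension three such behaviour is expected to be non-generic \cite{Cho02}. In dimension four, Di Giovanni \cite{DG20} and Appleton \cite{App23} proved that whole classes of U(2)-invariant metrics, defined by inequalities, lead to Type-II singularities. The models are the Bryant soliton and the Eguchi--Hanson space respectively. In both works the manifold is non-compact and has a cylindrical end. Other closed examples are known in high dimension under symmetry \cite{Sto24} and for K\"ahler metrics on certain Fano manifolds \cite{LTZ24}. To our knowledge, no Type-II singularity on a closed manifold was known to survive all small perturbations of the initial metric. We show that this does happen in dimension four.

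Let $(F,g_F,f)$ be the U(2)-invariant shrinking soliton of Feldman, Ilmanen and Knopf \cite{FIK03} on the blow-up of $\C^2$ at the origin. Set $\zeta=e^{2\pi i/9}$ and
\[
\Gamma=\langle\operatorname{diag}(\zeta,\zeta^{-1})\rangle\cong\Z_9,\qquad X=F/\Gamma .
\]
The orbifold $X$ has two singular points $p_1,p_2$. The tangent cone at each of them is the asymptotic cone of a Ricci-flat ALE manifold $Y$, a free $\Z_3$-quotient of a Gibbons--Hawking space with three centres. Let $Z$ be the compact manifold with boundary $S^3/\Gamma$ obtained from a sublevel set of $f$ in $X$ by replacing small balls about $p_1$ and $p_2$ with large balls in $Y$. Details are given in Section \ref{setting}.

\begin{definition}
We denote by $\cM$ the class of closed oriented four-manifolds that contain a copy of $Z$.
\end{definition}

The class $\cM$ contains the double of $Z$, and it is preserved by connected sum with any closed oriented four-manifold. Our main result is the following.

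\begin{theorem}\label{main}
Every $M\in\cM$ carries a non-empty $C^\infty$-open set $\cU$ of Riemannian metrics such that the Ricci flow starting at any $g_0\in\cU$ develops a Type-II singularity at some $T<\infty$.
\end{theorem}

We can also identify the singularity models and the blow-up rate. They do not depend on $g_0$.

\begin{theorem}\label{mainbis}
The set $\cU$ can be chosen so that each of these solutions has the following properties.
\begin{itemize}
\item[(i)] \emph{(An orbifold appears at the parabolic scale.)} As $t\nearrow T$, the manifolds $(M,(T-t)^{-1}g(t))$, based at points of maximal curvature, converge to $X$. The convergence is smooth away from $p_1$ and $p_2$.
\item[(ii)] \emph{(The Type-II model is Ricci-flat.)} With the same base points, the manifolds $(M,\sup_M|\Rm_{g(t)}|\cdot g(t))$ converge smoothly to $Y$.
\item[(iii)] \emph{(Blow-up rate.)} We have
\[
\sup_M|\Rm_{g(t)}|=(T-t)^{-q+o(1)},\qquad q=2-\tfrac1{\sqrt2}>1.
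\]
\end{itemize}
\end{theorem}

The simplest examples we know are simply connected.

\begin{corollary}\label{delpezzo}
The conclusions of Theorems \ref{main} and \ref{mainbis} hold on $\CP^2\#8\overline{\CP}{}^2$, and on its connected sum with any closed oriented four-manifold.
\end{corollary}

Let us explain the mechanism. A small hyperk\"ahler ALE space glued into an orbifold point is expected to move through its moduli space by a linear ODE, whose coefficients are given by half of the curvature of the orbifold at that point. This goes back to Biquard's obstruction \cite{Biq13}. It was used for the Ricci flow by Brendle and Kapouleas \cite{BK17} and by Deruelle and Ozuch \cite{DO24}, who introduced a corresponding notion of stability and showed that spherical and cylindrical orbifolds are unstable. On the exceptional curve of $F$ the ODE has, in the anti-self-dual directions, one mode that grows relative to the parabolic scale and two that decay. Our observation is that for the group $\Gamma$ one can resolve both orbifold points by a space $Y$ whose fundamental group excludes the growing mode.

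The behaviour at the parabolic scale is controlled by the recent theorem of Kim and Ozuch \cite{KO26} on the dynamical stability of $F$, which builds on \cite{NO25}. We use it as stated in Theorem \ref{KO} below. The ALE regions are controlled without fixing a gauge or constructing an approximate solution. The point is that the anti-self-dual block of the curvature operator satisfies a heat equation that does not involve the large curvature of $Y$. The Bianchi identity then determines the Ricci tensor on $Y$ in terms of that block.

\subsection*{Outline.}
In Section 2 we describe $X$, $Y$ and the initial data. In Section 3 we divide the flow into stages and derive curvature estimates on each stage from a bound on the Ricci tensor and the anti-self-dual Weyl tensor. In Section 4 we use Perelman's entropy to show that the limit at the parabolic scale is $X$. In Section 5 we analyse the limit at the scale of the curvature, improve the assumed bound and compute the rate at which $Y$ shrinks. The main results are proved in Section 6, and Corollary \ref{delpezzo} in Section 7.

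\section{Setting}\label{setting}

\subsection{Curvature terms.}
On an oriented four-manifold let $\cR$ be the curvature operator, normalized to be the identity on the unit sphere. For $\omega\in\Lambda^-$ we write
\[
\cR\omega=S\omega+B\omega,\qquad S\omega\in\Lambda^-,\quad B\omega\in\Lambda^+ .
\]
Thus $S=W^-+R/12$, and $B$ is equivalent to the trace-free Ricci tensor. We set
\[
P=|\Ric|+|S|.
\]
If $\{\omega_a\}$ is an orthonormal frame of $\Lambda^-$, the 2-forms $\cR\omega_a$ are, up to a universal factor, the components of the curvature of the bundle $\Lambda^-$. If $e_1,e_2$ are orthonormal and $\xi=e_1\wedge e_2=(\xi^++\xi^-)/\sqrt2$ with $\xi^\pm\in\Lambda^\pm$, then
\begin{equation}\label{trace}
\Ric(e_1,e_1)+\Ric(e_2,e_2)=\frac R2-2\langle S\xi^-,\xi^-\rangle+2\sqrt2\,\langle\cR\xi^-,\xi\rangle .
\end{equation}
Indeed, both sides equal $R/2+2\langle B\xi^-,\xi^+\rangle$.

Write $\Box=\partial_t-\Delta$, using Uhlenbeck's trick for tensors. Along the Ricci flow \cite{Ham86}
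\begin{equation}\label{evol}
\Box\Rm=\Rm*\Rm,\qquad\Box\Ric=\Rm*\Ric,\qquad\Box S=S*S+B*B.
\end{equation}
Commuting $\nabla$ with $\Box$ on sections of $\operatorname{End}(\Lambda^-)$ produces only the curvature of $\Lambda^-$, the Ricci tensor and their first derivatives. Hence
\begin{equation}\label{evolgrad}
|\Box\nabla S|\le CP\,(|\nabla S|+|\nabla\Ric|).
\end{equation}
The tensor $W^+$ does not appear in \eqref{evolgrad} or in the last equation of \eqref{evol}.

\subsection{The orbifold soliton.}
We give $F$ its complex orientation and normalize it by $\Ric+\nabla^2f=\frac12g_F$. It is K\"ahler and asymptotically conical, and $\nabla f$ is $1/\sqrt2$ times the Euler vector field \cite{FIK03}. Let $E\subset F$ be the exceptional curve.

The group $\Gamma$ acts freely away from two points of $E$. In the chart $(z_1,w=z_2/z_1)$ about the first one, the generator acts with weights $(\zeta,\zeta^{-2})$. In the coordinates $(z_1,\bar w)$ the weights are $(\zeta,\zeta^2)$. The second point is symmetric. Thus the tangent cones of $X$ at $p_1$ and $p_2$ are isometric, reversing orientation, to
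\begin{equation}\label{cone}
\C^2/\langle\operatorname{diag}(\zeta,\zeta^2)\rangle .
\end{equation}

\begin{lemma}\label{eigen}
Along $E$ we have $R=2-\sqrt2$, and the eigenvalues of $S$ are $-\frac12,-\frac12,1+\frac R4$. In particular $\frac R2-2(-\frac12)=q$.
\end{lemma}

\begin{proof}
The curve $E$ is the fixed set of the central circle of U(2), so it is a totally geodesic round sphere. Since $\nabla f=0$ on $E$, we have $\Ric=\frac12g_F$ on $TE$. Since $c_1(F)\cdot E=1$, the area of $E$ is $4\pi$ and its curvature is $1$. The planes spanned by a tangent and a normal vector all have the same curvature by symmetry, and this must then be $-\frac14$. Moreover $\Delta f=\sqrt2$ on $E$, so $R=2-\sqrt2$.

Let $e_1,e_2=Je_1$ be tangent and $e_3,e_4=Je_3$ be normal to $E$, and write $e_{ab}=e_a\wedge e_b$. As $F$ is K\"ahler, $\cR$ annihilates $e_{13}-e_{24}$ and $e_{14}+e_{23}$. Hence $S=2\cdot(-\frac14)$ on the plane spanned by $e_{13}+e_{24}$ and $e_{14}-e_{23}$, which is an eigenspace because the circle rotates it. Finally $\operatorname{tr}S=R/4$.
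\end{proof}

\subsection{The Ricci-flat space.}
Let $\widetilde Y$ be the Gibbons--Hawking ALE space whose centres are the vertices of an equilateral triangle in $\R^3$. In the complex structure orthogonal to the triangle it is the surface $\{xy=z^3-1\}$. The map $(x,y,z)\mapsto(\zeta^3x,\zeta^6y,\zeta^3z)$ generates a free isometric action of $\Z_3$, and we let $Y$ be the quotient \cite{Suv12,Wri12}. Writing $x=u^3$, $y=v^3$, $z=uv$ at infinity, we see that $Y$ is asymptotic to \eqref{cone}. The rate of convergence is $O(r^{-4})$. We scale $Y$ so that $\max|\Rm|=1$ and we give it the orientation \emph{opposite} to the complex one. Then $S\equiv0$ and $B\equiv0$, and $Y$ can be glued to $X$ compatibly with the orientations. We need two further facts.

\begin{itemize}
\item[(Y1)] The parallel sections of $\Lambda^-\widetilde Y$ form the space $\R^3$ above, on which the deck group acts by rotating the triangle. Over each side of the triangle lies a 2-sphere, calibrated by the form corresponding to the direction of that side. These three spheres generate $H_2(\widetilde Y)$ and are permuted by the deck group. They are holomorphic with normal bundle of degree $-2$, so they have no Jacobi fields.
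\item[(Y2)] By the classification in \cite{Kro89,Suv12,Wri12}, a Ricci-flat ALE four-manifold with $W^-=0$, fundamental group $\Z_3$ and group at infinity of order $9$ is homothetic to $Y$.
\end{itemize}

\begin{lemma}\label{forms}
There is $C_Y<\infty$ such that every bounded closed self-dual 2-form $\beta$ on $\widetilde Y$ satisfies
\[
\sup|\beta|\le C_Y\Big(\limsup_{\infty}|\beta|+\max_\Sigma\Big|\int_\Sigma\beta\Big|\Big),
\]
where $\Sigma$ ranges over the three spheres.
\end{lemma}

\begin{proof}
The Bochner formula and the refined Kato inequality $|\nabla\beta|^2\ge\frac32|\nabla|\beta||^2$ \cite{CGH00} give $\Delta|\beta|^{1/2}\ge-C|\Rm||\beta|^{1/2}$. Since $|\Rm|=O(r^{-6})$, Green's representation yields
\[
|\beta|^{1/2}\le\limsup_\infty|\beta|^{1/2}+C(1+r)^{-2}\sup|\beta|^{1/2}.
\]
If the lemma failed, we could normalize a sequence of counterexamples by $\sup|\beta|=1$ and pass to a limit. By the last inequality the limit $\beta$ is non-zero and is $O(r^{-4})$. It has zero periods. Radial integration gives a primitive of size $O(r^{-3})$ on the end. As $\beta$ is exact and $H^1(S^3/\Z_3;\R)=0$, this extends to a global primitive $\alpha$. Then $\int|\beta|^2=\int d\alpha\wedge d\alpha=0$, a contradiction.
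\end{proof}

\subsection{Convergence and regularity.}
We say that $(M,g,x)$ is \emph{$\delta$-close} to a pointed manifold $(N,o)$ if there is an embedding of $B(o,1/\delta)$, taking $o$ to $x$, that pulls $g$ back to within $\delta$ of the metric of $N$ in $C^{\lfloor1/\delta\rfloor}$. We say that $(M,g,x_1,x_2)$ is $\delta$-close to $X$ if there is a $\delta$-Gromov--Hausdorff approximation from $B(p_1,1/\delta)$ to $B(x_1,1/\delta)$, taking $p_i$ to $x_i$, which is such an embedding outside $B(p_1,\delta)\cup B(p_2,\delta)$. Convergence to other orbifolds is understood in the same way.

Let $\rr(x)$ be the supremum of the radii $r$ such that $|\Rm|\le r^{-2}$ and $\operatorname{inj}\ge r$ on $B(x,r)$. We use the following standard results.

\begin{itemize}
\item[(R1)] \emph{Pseudolocality} \cite{Per02,Lu10}. There is $c>0$ such that on a closed Ricci flow $\rr(x,t')\ge c\,\rr(x,t)$ for $0\le t'-t\le c\,\rr(x,t)^2$. If instead $|\Ric|\le r^{-2}$ and the harmonic radius at $(x,t)$ is at least $r$, then $|\Rm|(x,t')\le C/(t'-t)$ for $0<t'-t\le cr^2$.
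\item[(R2)] \emph{Bounded Ricci curvature} \cite{And90,CC96,Col97,CN15}. A ball of almost Euclidean volume has a definite harmonic radius at its centre, with $W^{2,p}$ control of the metric. Under non-collapsed convergence volumes converge, and the convergence is $C^{1,\alpha}$ on the regular part. If the Ricci curvature tends to zero, a limit with constant volume ratio about a point is a cone. In dimension four all such cones, including all tangent cones, are of the form $\R^4/\Gamma'$ with $\Gamma'$ acting freely on $S^3$. A complete Ricci-flat four-manifold with Euclidean volume growth is ALE.
\end{itemize}

Fix $o\in E$. The next statement is a special case of \cite[Theorems A and B(1)]{KO26} and of the rigidity corollary to them.

\begin{known}[Kim--Ozuch]\label{KO}
For every sufficiently large $L$ there is $\delta_1>0$ such that the following hold.
\begin{itemize}
\item[(a)] Let $(N,G,z)$ be closed and $\delta_1$-close to $(F,o)$, with $\rr\ge L$ outside $B(z,L^2)$. Then the Ricci flow from $G$ has maximal time $T_G\in(\frac9{10},\frac{11}{10})$. As $t\nearrow T_G$ the metrics $(T_G-t)^{-1}G(t)$, based at points of maximal curvature, converge to $F$.
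\item[(b)] A complete shrinker with $\Ric+\nabla^2\phi=g/2\tau$, $\tau\in[\frac12,2]$, which is $\delta_1$-close to $(F,o)$ is homothetic to $F$.
\end{itemize}
\end{known}

In \cite{KO26} part (b) is stated for $\tau=1$. The version above follows because $\tau\to1$ as $\delta_1\to0$. Otherwise, passing the potentials to the limit, after dividing by the size of their gradients if these are unbounded, we would obtain on $F$ a non-zero vector field $V$ with $\nabla V$ a constant multiple of the identity. There is no such field.

\subsection{Initial data for the Ricci flow.}\label{initial}
Let $M\in\cM$. Fix a metric on the complement of $Z$ that agrees with the asymptotic cone of $X$ near its boundary. For large $j$ we multiply it by $j^2$ and glue it to $X$ by a cut-off function on $\{j^2/4\le f\le j^2\}$. We let $\Omega\subset M$ be the compact domain bounded by $\{f=j^2/16\}$.

Next we glue $j^{-2}g_Y$ to $X$ near each $p_i$, by a cut-off function at distance $r\sim j^{-2/3}$. At this distance both metrics differ from the flat cone by $O(r^2)$, with the corresponding bounds on derivatives. We obtain a metric on $M$. If $\cU_j$ is a sufficiently small $C^\infty$-neighbourhood of it, every $g\in\cU_j$ has points $x_1,x_2$ with the following properties, where $\rho=\min\{1,\ j^{-1}+d(\cdot,\{x_1,x_2\})\}$ and the constants are independent of $j$.
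\begin{itemize}
\item[(I1)] As $j\to\infty$, $(M,g,x_1,x_2)$ converges to $X$ and $(M,j^2g,x_i)$ converges to $Y$. The point $x_i$ is a maximum of $|\Rm|$ on a ball of fixed radius.
\item[(I2)] We have $P\le K_0$ and $|\nabla S|\le Cj^{2/3}$. For $m\le j$,
\[
|\nabla^m\Rm|\le C_m(j^{-4}\rho^{-6}+1)\rho^{-m},\qquad|\nabla^m\Ric|+|\nabla^mS|\le C_m\rho^{-m}.
\]
\item[(I3)] Outside a ball of fixed radius about $x_1$ we have $\rr\ge c\min\{d(x_1,\cdot),j\}$.
\end{itemize}

\section{Analysis of the Ricci flow}

We consider Ricci flows starting in $\cU_j$. The argument involves constants $A,\sigma,L,\delta$, which are chosen in this order. The constant $A\ge2K_0$ is fixed in Lemma \ref{ricci}. Then $\sigma$ is taken small, $L$ large and $\delta$ small, and finally $j$ is large. The letters $c$, $C$ denote positive constants that may depend on $M,A,\sigma,L$, but not on $\delta$, on $j$ or on the index $k$ below.

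\subsection{Stages.}

\begin{definitionn}\label{stage}
A \emph{stage} is a pair $(t,\tau)$, together with points $x_1,x_2$, such that $\hat g=\tau^{-1}g(t)$ satisfies the following conditions.
\begin{itemize}
\item[(i)] $(M,\hat g,x_1,x_2)$ is $\delta$-close to $X$.
\item[(ii)] The point $x_i$ maximizes $|\Rm_{\hat g}|$ on $B(x_i,\delta)$. With $\eps_i=|\Rm_{\hat g}|(x_i)^{-1/2}$, the manifold $(M,\eps_i^{-2}\hat g,x_i)$ is $\delta$-close to $Y$, based at a point of maximal curvature.
\item[(iii)] $P_{\hat g}\le A/2$.
\end{itemize}
A \emph{chain} is a finite or infinite sequence of stages $(t_k,\tau_k)$, starting with $(0,1)$, in which consecutive stages satisfy
\begin{equation}\label{chain}
\begin{gathered}
t_{k+1}=t_k+\sigma\tau_k,\qquad\Big|\frac{\tau_{k+1}}{\tau_k}-(1-\sigma)\Big|\le\frac\sigma{10},\qquad P\le\frac A{\tau_k}\ \text{ on }[t_k,t_{k+1}],\\
d_{t_k}(x_i^k,x_i^{k+1})\le\sqrt{\tau_k},\qquad\eps_i^{k+1}\le(1-\sigma)^{1/8}\eps_i^k .
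\end{gathered}
\end{equation}
\end{definitionn}

For large $j$ the pair $(0,1)$ is a stage, and $\eps_i^k\le2/j$ along any chain. Summing \eqref{chain} we find
\begin{equation}\label{times}
|t_k+\tau_k-1|\le\tfrac19,\qquad t_k+\sigma\tau_k-t_l\le2\tau_l\quad(l\le k).
\end{equation}
Our goal is to show that every finite chain can be extended.

Fix a chain up to the index $k$. We translate and rescale the flow so that $(t_k,\tau_k)=(0,1)$. Let $\sigma^+\in(0,\sigma]$ be the largest number such that $P\le A$ on $[0,\sigma^+]$. The solution is smooth up to and including $\sigma^+$ by \cite{Ses05}. Set $\sigma^-=\sigma$ if $k\ge1$ and $\sigma^-=0$ if $k=0$. On $J=[-\sigma^-,\sigma^+]$ we have $P\le A$, so all the metrics $g(t)$ are $e^{A\sigma}$-bi-Lipschitz to $g(0)$. Using the distance $d$ of $g(0)$ we define
\[
\rho_i=\eps_i+d(x_i,\cdot),\qquad\rho=\min\{\rho_1,\rho_2,1\},\qquad w=\rho^{-1/2}+\sum_{i=1}^2\eps_i\rho_i^{-3}.
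\]

\begin{lemma}\label{exterior}
We have $\rr(x,t)\ge L$ whenever $d(x_1,x)\ge L^2$ and $t\in[0,\sigma^+]$. Moreover, the $\Gamma$-cover of the region close to $X$ extends over $\Omega\setminus(B(x_1,\delta)\cup B(x_2,\delta))$.
\end{lemma}

\begin{proof}
We return to the original scale. Let $l$ be the last index less than $k$ for which $d_{t_l}(x_1^l,x)<L^2\sqrt{\tau_l}$. By \eqref{chain} this distance is at least $\frac12L^2\sqrt{\tau_l}$. Since $X$ is asymptotically conical, $\rr(x,t_l)\ge c_0L^2\sqrt{\tau_l}$ with $c_0$ independent of $L$. If there is no such index, the same holds with $l=0$ by (I3). For large $L$ the first claim now follows from (R1) and \eqref{times}.

The annuli $\{\frac12L^2\sqrt{\tau_l}\le d_{t_l}(x_1^l,\cdot)\le L^2\sqrt{\tau_l}\}$ are close to conical annuli in $X$, and consecutive ones overlap along isotopic cross-sections. Hence the part of $\Omega$ outside the last annulus is a collar of $\partial\Omega$. This gives the second claim.
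\end{proof}

\subsection{Curvature estimates.}
We first describe the scales between $\eps_i$ and $1$.

\begin{lemma}\label{necks}
Let $\sigma$ and $\delta$ be small.
\begin{itemize}
\item[(a)] Consider any sequence of flows as above, times $t\in J$ and radii $r\to0$ with $\eps_i/r\to0$. Then $(M,r^{-2}g(t),x_i)$ subconverges to a cone $\R^4/\Gamma'$ with $|\Gamma'|=9$.
\item[(b)] For $t\in J$ the harmonic radius of $g(t)$ is at least $c\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
The volume ratio of $Y$ tends to $\frac19$ at infinity, and that of $X$ tends to $\frac19$ at $p_i$. By Definition \ref{stage}, the bi-Lipschitz bound and Bishop--Gromov, there is $L_0$ such that
\begin{equation}\label{ratio}
\Big|\frac{\operatorname{Vol}_tB_t(x_i,r)}{\omega_4r^4}-\frac19\Big|\le\frac1{100}\qquad\text{for }L_0\eps_i\le r\le L_0^{-1},\ t\in J.
\end{equation}
By (R2), the tangent cones of the limit in (a) at the base point and at infinity have volume ratios equal to reciprocals of integers. By \eqref{ratio} both are $\frac19$. So the volume ratio is constant, and the limit is a cone of the stated form.

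By (a) and a contradiction argument there is $L_1$, independent of $\delta$, such that (b) holds where $L_1\eps_i\le\rho_i\le L_1^{-1}$. At all other points, balls of radius $c\rho$ have almost Euclidean volume at time $0$. This follows from the closeness to $Y$ and $X$, for $\delta$ small, and from Lemma \ref{exterior}. If $A\sigma$ is less than a universal constant, these balls have almost Euclidean volume for all $t\in J$, and (R2) applies.
\end{proof}

The next estimate breaks the scale invariance in the intermediate region. It is analogous to the decay estimate of Bando \cite{Ban90} for Einstein metrics.

\begin{lemma}\label{decay}
On $[-\sigma^-/2,\sigma^+]$ we have
\[
|\nabla^m\Rm|\le C_mw\rho^{-m},\qquad|\nabla^m\Ric|+|\nabla^mS|\le C_m\rho^{-m}.
\]
If $k=0$ we restrict to $m\le j/2$.
\end{lemma}

\begin{proof}
Fix $t\in J$ and $i$. For $\eps_i\le r\le r_0$, with $r_0$ small and fixed, set
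\[
a(r)=\Big(r^{-4}\int_{r\le\rho_i\le2r}|\Rm|^4\Big)^{1/4},\qquad w(r)=r^{-1/2}+\eps_ir^{-3}.
\]
By Lemma \ref{necks}(b), $a(r)\le Cr^{-2}$. We claim that $a(r)\le Cw(r)$.

If not, there is a sequence of flows and times for which $\sup a/w\to\infty$. Choose $r_n$ where $a/w$ is at least half of its supremum. Since $a\le Cr^{-2}$, we have $r_n\to0$ and $\eps_i/r_n\to0$. Also $a(r_n)\to\infty$. After rescaling by $r_n$, the metrics converge in $C^{1,\alpha}_{\rm loc}$ to a flat cone minus its vertex. The tensors $U_n=W^+/a(r_n)$ have $L^4$-average at most $C(s^{-1/2}+s^{-3})$ on the annulus of radius $s$. The remaining part of $\Rm/a(r_n)$ tends to zero uniformly because $P\le A$.

By the Bianchi identity, $\operatorname{div}W^+$ is linear in $\nabla\Ric$. Hence $\operatorname{div}U_n\to0$ in $W^{-1,4}_{\rm loc}$. The divergence has injective symbol on self-dual Weyl tensors, so a subsequence converges strongly in $L^4_{\rm loc}$. The limit lifts to a non-zero tensor $U$ on $\R^4\setminus\{0\}$ with $\operatorname{div}U=0$. It is harmonic and satisfies the refined Kato inequality $|\nabla U|^2\ge\frac53|\nabla|U||^2$ \cite{CGH00}. Therefore $|U|^{1/3}$ is subharmonic, and it is at most $C(s^{-1/6}+s^{-1})$. Comparison with $\eta(1+s^{-2})$ for every $\eta>0$ gives $U=0$. This contradiction proves the claim.

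By Lemma \ref{necks}(b) and (R1), $|\Rm|\le C\rho^{-2}$ on $[-3\sigma^-/4,\sigma^+]$. For $k=0$ we also use (I2) here. By Shi's estimates, \eqref{evol} is then a linear system with controlled coefficients on parabolic cylinders of radius $c\rho$. The lemma follows from the local estimates for this system, together with the claim and the bound $P\le A$. When $k=0$ these estimates extend to the initial time by (I2).
\end{proof}

Let $H(x,t;y,t')$ be the heat kernel, so that $\int H\,dV_{t'}(y)=1$. The Ricci curvature is bounded and unit balls have volume bounded below. Hence $H\le C(t-t')^{-2}e^{-d^2(x,y)/C(t-t')}$; see for instance \cite{CTY11}. Balls of radius $r\le1$ have volume at most $Cr^4$, so
\begin{equation}\label{kernel}
\int H\rho^{-1}\,dV_{t'}\le\frac C{\sqrt{t-t'}},\qquad\int_{t-\eta}^t\!\int Hw\,dV_{t'}\,dt'\le C\Big(\eta^{3/4}+\sum_i\frac{\eps_i}{\rho_i(x)}\Big).
\end{equation}
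For the terms $\eps_i\rho_i^{-3}$ one first integrates in time, which bounds the kernel by $Cd^{-2}$.

\begin{lemma}\label{lipschitz}
On $[0,\sigma^+]$ we have $|\nabla S|\le C$ if $k\ge1$, and $|\nabla S|\le C\min\{j^{2/3},t^{-1/2}\}$ if $k=0$.
\end{lemma}

\begin{proof}
By \eqref{evolgrad} and Lemma \ref{decay} we have $|\nabla S|\le C\rho^{-1}$ and $\Box|\nabla S|\le C\rho^{-1}$. Apply Duhamel's formula from the time $-\sigma^-/2$ and use \eqref{kernel}. For $k=0$ use also (I2).
\end{proof}

\subsection{The orbifold limit.}
From now on we consider sequences of normalized flows of one of two kinds:
\begin{itemize}
\item[(a)] flows with finite chains, starting in $\cU_j$, where $j\to\infty$;
\item[(b)] one flow with an infinite chain, normalized at the indices $k\to\infty$.
\end{itemize}
We call these \emph{degenerating sequences}. In both cases $\eps_i\to0$. We pass to subsequences without comment. In particular $\sigma^+$ converges, and either $k=0$ or $k\ge1$ throughout.

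\begin{lemma}\label{orbifold}
On $[-\sigma^-/4,\sigma^+]$ a degenerating sequence converges to a smooth complete Ricci flow $(O,h(t))$ on an orbifold with two singular points. It satisfies $|\nabla^m\Rm|\le C_m$ for all $m$. Moreover $O=\widetilde O/\Gamma$ for a smooth manifold $\widetilde O$.
\end{lemma}

\begin{proof}
By Lemmas \ref{necks} and \ref{decay} the convergence is smooth away from the limits of $x_1$ and $x_2$. In the limit $|\nabla^m\Rm|\le C_m\rho^{-1/2-m}$.

Let $u$ be the norm of $\nabla^m\Rm$, and suppose that on the limit
\begin{equation}\label{removable}
u\le C\rho^{-1},\qquad|\nabla u|\le C\rho^{-2},\qquad\Box u\le C\rho^{-1}.
\end{equation}
We claim that $u$ is bounded at all later times, and up to the initial time if it is initially bounded. Multiply the corresponding function on $M$ by a cut-off that vanishes on $\{\rho\le r\}$ and equals one on $\{\rho\ge2r\}$, and apply Duhamel's formula at a point with $\rho$ bounded below. The cut-off produces an error $O(r^{-3})$ on a set of volume $O(r^4)$. Passing to the limit in the sequence, and then letting $r\to0$, we obtain the claim from \eqref{kernel}.

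Now \eqref{removable} holds for $m=0$. If the derivatives of $\Rm$ of order less than $m$ are bounded, Shi's local estimates on cylinders of radius $c\rho$ give \eqref{removable} for $m$. By induction all the derivatives are bounded on $[-\sigma^-/4,\sigma^+]$. If $k=0$ we use that the initial limit is $X$.

By Lemma \ref{necks}(a), a punctured neighbourhood of each singular point is finitely covered by a punctured ball on which the metric is asymptotically Euclidean at the puncture. Since all the derivatives of the curvature are bounded, the metric extends smoothly across it, as in \cite[Section 5]{BKN89}. So does its time derivative. The covers in Lemma \ref{exterior} converge to a $\Gamma$-cover of the regular part of $O$. It restricts to the universal cover of each punctured neighbourhood, so its completion $\widetilde O$ is smooth.
\end{proof}

\section{The singularity model at the parabolic scale}

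\subsection{Entropy.}
For $\int u^2\,dV=1$ let
\[
\cW(g,u,\tau)=\int\big(\tau(4|\nabla u|^2+Ru^2)-u^2\log u^2\big)\,dV-4-2\log(4\pi\tau),
\]
and let $\mu(g,\tau)$ be the infimum over compactly supported $u$. If $\Gamma$ acts by isometries, $\mu^\Gamma$ denotes the infimum over invariant $u$. It exceeds the entropy of the quotient by $\log9$. On closed flows $\mu(g(t),\tau-t)$ and $\mu^\Gamma(g(t),\tau-t)$ are non-decreasing \cite{Per02}.

The soliton $F$ has $\mu_F:=\mu(g_F,1)=\log0.672\ldots<-\frac14$ \cite{CHI04}. This value is attained by a multiple of $e^{-f/2}$, and $\mu(g_F,\tau)\ge\mu_F$ for every $\tau$ \cite{LW20}. With $\mu_X=\mu_F-\log9$ we therefore have
\begin{equation}\label{muX}
\mu_X\le\mu(g_X,\tau)\le\mu_X+2(\tau-1-\log\tau).
\end{equation}

\begin{lemma}\label{localize}
Let $(N_n,G_n,z_n)$ be closed four-manifolds with uniformly bounded Ricci curvature and unit balls of volume bounded below. Assume that they converge to a complete orbifold $(N,G)$, and that $\rr\ge\sqrt L$ outside $B(z_n,2L^2)$. Let $\tau_n\to\tau\in[\frac12,2]$. If $L$ is large, the following hold.
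\begin{itemize}
\item[(a)] $\limsup\mu(G_n,\tau_n)\le\mu(G,\tau)$.
\item[(b)] If $\cW(G_n,u_n,\tau_n)\le\lambda\le-\frac14$ for all $n$, then $\mu(G,\tau)\le\lambda$. Moreover, $u_n^2\,dV$ has mass bounded below on a fixed compact subset of the regular part.
\end{itemize}
The same is true for $\mu^\Gamma$ and invariant $u_n$, if $\Gamma$ acts isometrically and fixes $z_n$.
\end{lemma}

\begin{proof}
Test functions on $N$ can be taken to vanish near the singular points, and can then be transplanted to $N_n$. This proves (a).

For (b), the uniform Sobolev inequality bounds $u_n$ in $H^1$ and in $L^4$. So a logarithmic cut-off near the singular points changes $\cW$ by an arbitrarily small amount. Among many disjoint distant annuli about $z_n$ we can find one that carries arbitrarily small mass. Split $u_n$ by a partition $\chi_1^2+\chi_2^2=1$ with bounded gradients supported in that annulus. Let $v_1,v_2$ be the normalized inner and outer pieces and let $m$ be the mass of the inner one. Then
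\[
\cW(u_n)\ge m\,\cW(v_1)+(1-m)\,\cW(v_2)-\eta,
\]
with $\eta$ as small as we like. Where $v_2$ is supported the metric is almost Euclidean on a large scale. Hence the Euclidean logarithmic Sobolev inequality gives $\cW(v_2)\ge-\frac18$ if $L$ is large. Also $\cW(v_1)\ge\mu(G,\tau)-o(1)$, and $\mu(G,\tau)$ is finite. Since $\lambda\le-\frac14$, both assertions follow. In the invariant case we use invariant cut-offs.
\end{proof}

\begin{lemma}\label{pinched}
Let $G_n(t)$, $t\in[0,\eta]$, be Ricci flows that satisfy the assumptions of Lemma \ref{localize} uniformly in $t$ and converge to a smooth orbifold flow $G(t)$. Suppose that
\[
\mu(G_n(\eta),\tau_n-\eta)\le-\tfrac14,\qquad\mu(G_n(\eta),\tau_n-\eta)-\mu(G_n(0),\tau_n)\to0,
\]
or that the same holds for $\mu^\Gamma$. Then $G(0)$ is a gradient shrinker with $\Ric+\nabla^2\phi=G(0)/2\tau$.
\end{lemma}

\begin{proof}
Take a minimizer at time $\eta$ and evolve its square backwards by the conjugate heat equation. Write the solution as $v_n=(4\pi(\tau_n-t))^{-2}e^{-\phi_n}$. By Perelman's formula
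\[
\int_0^\eta2(\tau_n-t)\int\Big|\Ric+\nabla^2\phi_n-\frac{G_n}{2(\tau_n-t)}\Big|^2v_n\,dV\,dt\to0.
\]
For $t<\eta$ the functions $v_n$ converge smoothly on the regular part, by the mass bound and interior estimates. By Lemma \ref{localize}(b) the limit is non-zero at time $\eta/2$, so it is positive at earlier times. Thus the soliton equation holds on the regular part for $t<\eta/2$. It gives bounds on all derivatives of $\phi$ near the singular points, so $\phi$ extends smoothly.
\end{proof}

\subsection{Identification of the limit.}

\begin{proposition}\label{limitX}
If $\delta$ is small, the limit of any degenerating sequence satisfies $(O,h(0))\cong(X,\tau_*g_X)$ for some $\tau_*$. For $t\ge0$ it is the self-similar solution, so $h(t)$ is isometric to $(\tau_*-t)g_X$. We have $\tau_*\to1$ uniformly as $\delta\to0$. For a sequence of kind \emph{(b)}, $\tau_*=\lim(T-t_k)/\tau_k$, where $T=\lim t_k$.
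\end{proposition}

\begin{proof}
If $k=0$ then $O=X$ by (I1), and only the uniqueness argument below is needed. In general the bounds of Lemma \ref{orbifold} do not depend on $\delta$. By compactness, $(\widetilde O,h(0))$ is therefore as close to $F$ as we wish when $\delta$ is small, also near the fixed points of $\Gamma$.

It suffices to prove that $h(0)$ is a shrinker with constant $\tau_*\in[\frac12,2]$. Indeed, $\widetilde O$ is then homothetic to $F$ by Theorem \ref{KO}(b). Up to conjugacy there are finitely many isometric actions of $\Gamma$ on $F$, so for small $\delta$ the quotient is homothetic to $X$, with factor $\tau_*$ close to $1$. The flow on $\widetilde O$ is complete with bounded curvature, so it is the self-similar one by \cite{CZ06}.

\emph{Sequences of kind (a).} Apply Lemma \ref{localize}(b) to the initial metrics, which converge to $X$. By \eqref{muX} their entropy is at least $\mu_X-o(1)$, uniformly at all scales in $[\frac12,2]$. By monotonicity and \eqref{times}, the normalized metrics satisfy $\mu(g(0),\tau)\ge\mu_X-o(1)$ for $\tau\in[0.9,1.1]$. Lemma \ref{localize}(a) then gives
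\begin{equation}\label{lower}
\mu^\Gamma(\widetilde O,h(0),\tau)\ge\mu_F\qquad\text{for }\tau\in[0.9,1.1].
\end{equation}

We now approximate $\widetilde O$ by closed manifolds. Take the cover of $\Omega$ minus small balls about $x_1,x_2$, given by Lemma \ref{exterior}. Fill in the two inner boundary components with the corresponding balls of $\widetilde O$. We interpolate between the metrics on fixed annuli, where they converge smoothly to each other. By (R1), near $\partial\Omega$ the original flow stays close to a conical metric of size $j$ for $t\le2$. So we can fill in the outer boundary with a $\Gamma$-invariant ball that has bounded geometry at that scale. We obtain closed manifolds $(N,G_n)$ with isometric $\Gamma$-actions and uniformly bounded geometry, which converge smoothly to $(\widetilde O,h(0))$. Here $N$ is $F$ with a point added at infinity, so $b_2(N)=1$.

By Lemma \ref{exterior}, Theorem \ref{KO}(a) applies to $G_n$. Let $T_n$ be the singular time, and assume $T_n\to\tau_*\in[0.9,1.1]$. For $t$ near $T_n$, the region of $(T_n-t)^{-1}G_n(t)$ that is close to $F$ contains a sphere of self-intersection $\pm1$. Since $b_2(N)=1$, no two such spheres are disjoint. Hence $\Gamma$ moves the base points by a bounded rescaled distance, and it acts isometrically on the limit $F$. Every isometry of $F$ preserves $f$. We may therefore transplant invariant approximations of $e^{-f/2}$, and by monotonicity
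\[
\mu^\Gamma(G_n(t),T_n-t)\le\mu_F\qquad\text{for all }t<T_n .
\]
On the other hand, \eqref{lower} and Lemma \ref{localize}(b) give $\liminf\mu^\Gamma(G_n,T_n)\ge\mu_F$. On a short uniform interval $[0,\eta]$ the flows $G_n(t)$ satisfy the assumptions of Lemma \ref{pinched}. So $h(0)$ is a shrinker with constant $\tau_*$.

\emph{Sequences of kind (b).} By \eqref{chain} we have $(T-t_k)/\tau_k\in[\frac{10}{11},\frac{10}9]$. Transplanting a fixed test function from $X$ and using \eqref{muX}, we get $\mu(g(t_k),T-t_k)\le-\frac14$ for all $k$. So the non-decreasing function $\mu(g(t),T-t)$ has a finite limit, which is at most $-\frac14$. Lemma \ref{pinched} applies to the normalized flows on $[0,\sigma]$.
\end{proof}

\section{The singularity model at the curvature scale}

\subsection{The Ricci tensor of the bubbles.}
In this section we regard $\Ric$, $S$ and $B$ as bundle maps. They are always computed in the normalized metric $g(t)$, in which they are bounded, even when we view the manifold at the scale $\eps_i$.

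\begin{lemma}\label{bubble}
Consider a degenerating sequence and any times $t_n\in[0,\sigma^+]$.
\begin{itemize}
\item[(a)] The manifolds $(M,\eps_i^{-2}g(t_n),x_i)$ converge smoothly to a copy of $Y$, scaled by a factor in $[\frac12,2]$.
\item[(b)] The maps $S$ and $B$ converge smoothly to bounded maps $S_\infty$ and $B_\infty$ on $Y$, and $S_\infty$ is parallel.
\item[(c)] For every parallel section $\omega$ of $\Lambda^-\widetilde Y$, the 2-form $S_\infty\omega+B_\infty\omega$ is closed and has zero periods.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemmas \ref{necks} and \ref{decay} there is a smooth complete limit. It is Ricci-flat with $W^-=0$, because $\eps_i^2P\to0$. By \eqref{ratio} and (R2) it is ALE with group of order $9$. By Lemma \ref{necks}(a), the distance from $x_i$ at time $0$ has no critical points between the radii $L_1\eps_i$ and $L_1^{-1}$, for some $L_1$ independent of $\delta$. Together with Definition \ref{stage}(ii), this shows that the limit at time $0$ has fundamental group $\Z_3$. The limit at the times $t_n$ is $e^{A\sigma}$-bi-Lipschitz to it. Now (a) follows from (Y2).

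The convergence in (b) follows from Lemma \ref{decay}. By Lemma \ref{lipschitz} we have $\eps_i|\nabla S|\to0$, so $S_\infty$ is parallel.

For (c) we work on the threefold covers of large balls, with the metrics $\eps_i^{-2}g(t_n)$. The curvature of $\Lambda^-$ is then a fixed multiple of $\eps_i^2(S+B)$. We divide the Bianchi identity of this bundle by $\eps_i^2$ and pass to the limit, where the connection is flat. This shows that the form is closed. Let $\Sigma$ be one of the three spheres. The restriction of $\Lambda^-$ to $\Sigma$ has curvature $O(\eps_i^2)$. Patching the radial gauges on two hemispheres, we find a frame over $\Sigma$ whose connection form $a$ is $O(\eps_i^2)$. These frames converge to a parallel frame. In them the curvature is $da+a\wedge a$, so its integral over $\Sigma$ is $O(\eps_i^4)$. Dividing by $\eps_i^2$, we see that the periods vanish.
\end{proof}

We can now fix $A$ and improve the bound that defines $\sigma^+$.

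\begin{lemma}\label{ricci}
There is a choice of $A$, depending only on $X$, $Y$ and $K_0$, such that along every degenerating sequence
\[
\limsup\,\sup_MP(\cdot,\sigma^+)\le A/4.
\]
In particular $\sigma^+=\sigma$ for all but finitely many terms.
\end{lemma}

\begin{proof}
Set $K=\max\{K_0,\,4\sup_XP,\,1\}$. Fix a small $\eta>0$ and let $t'=\max\{\sigma^+-\eta,-\sigma^-\}$. We claim that
\begin{equation}\label{average}
\limsup\,\sup_{x}\int H(x,\sigma^+;y,t')P(y,t')\,dV_{t'}(y)\le K.
\end{equation}
If $t'>\sigma^+-\eta$, then $k=0$ and $t'=0$, and this follows from (I2). Otherwise $H\le C\eta^{-2}$, so small balls about $x_1$ and $x_2$ contribute arbitrarily little. Outside such balls we eventually have $P(\cdot,t')\le K$. This follows from Proposition \ref{limitX} and Lemma \ref{exterior} when $t'\ge0$. When $-\eta\le t'<0$ we use in addition the bounds on $\partial_t\Rm$ given by Lemmas \ref{decay} and \ref{orbifold}.

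By \eqref{evol} and Lemma \ref{decay} we have $\Box|\Ric|\le Cw$ and $\Box|S|\le C$. Duhamel's formula, \eqref{kernel} and \eqref{average} give at time $\sigma^+$
\[
|S|\le K+C\eta+o(1),\qquad|\Ric|\le K+C\Big(\eta^{3/4}+\sum_i\frac{\eps_i}{\rho_i}\Big)+o(1).
\]
Here $\eta$ is arbitrary. Therefore $\limsup P\le2K$ along any points where $\eps_i/\rho_i\to0$ for both $i$.

It remains to consider the limit of Lemma \ref{bubble} at the times $\sigma^+$. On it $|S_\infty|\le K$, and the upper limit of $|B_\infty|$ at infinity is at most a universal multiple of $K$. Let $\omega$ be a parallel anti-self-dual form of unit length. By Lemma \ref{bubble}, $B_\infty\omega$ is a closed self-dual form whose periods are those of the parallel form $-S_\infty\omega$. Lemma \ref{forms} then gives $|B_\infty|\le C_1K$, with $C_1$ depending only on $Y$. Since $R=4\operatorname{tr}S$, we conclude that $\limsup\sup P\le C_2K$, with $C_2\ge2$ depending only on $Y$. We take $A=4C_2K$.
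\end{proof}

\subsection{The size of the bubbles.}
For $t\in[0,\sigma]$ define $\eps_i(t)$ by $\eps_i(t)^{-2}=\max_{B(x_i,2\delta)}|\Rm_{g(t)}|$. By Lemmas \ref{decay} and \ref{bubble}, along a degenerating sequence this maximum is attained at distance $O(\eps_i)$ from $x_i$, and $\eps_i(0)=\eps_i$.

\begin{proposition}\label{rate}
Along a degenerating sequence we have, uniformly for $t\in[0,\sigma]$,
\[
\frac{\eps_i(t)^2}{\eps_i(0)^2}\longrightarrow\Big(1-\frac t{\tau_*}\Big)^q.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{bubble}(a), for every $t$ the threefold cover of a large ball about $x_i$, rescaled by $\eps_i(t)$, is arbitrarily close to a large ball in $\widetilde Y$. By (Y1) and the implicit function theorem, each of the three spheres perturbs to a unique nearby minimal sphere $\Sigma_t$, which depends smoothly on $t$. These three spheres are permuted by the deck group, so they have a common area $\mathcal A(t)$. The function $\mathcal A$ is smooth on $[0,\sigma]$, and $\mathcal A(t)/\eps_i(t)^2$ converges uniformly to the area of the spheres in $\widetilde Y$. Since $\Sigma_t$ is minimal,
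\[
\mathcal A'(t)=-\int_{\Sigma_t}\big(\Ric(e_1,e_1)+\Ric(e_2,e_2)\big),
\]
where $e_1,e_2$ is an orthonormal tangent frame. In particular $(\log\mathcal A)'$ is bounded. Identities of the kind used below for minimal surfaces appear in \cite{MW93}.

Fix $t\in(0,\sigma]$ and take the limit of Lemma \ref{bubble} at that time. By Lemma \ref{lipschitz}, the eigenvalues of $S$ are uniformly Lipschitz functions on $M$. So the eigenvalues of $S_\infty$ are those of $h(t)$ at its singular point. By Proposition \ref{limitX} and Lemma \ref{eigen} they are
\[
\frac1{\tau_*-t}\Big(-\frac12,\ -\frac12,\ 1+\frac{2-\sqrt2}4\Big).
\]
On $\widetilde Y$ the map $S_\infty$ is parallel and commutes with the deck group, which acts on $\R^3$ by a rotation of order three. The simple eigenvalue must therefore belong to the axis of this rotation. Thus the double eigenvalue belongs to the plane of the triangle.

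The spheres $\Sigma_t$ converge to a calibrated sphere. By (Y1), the section $\xi^-$ in \eqref{trace} converges to a parallel unit form $\omega$ lying in that plane. By Lemma \ref{bubble}(c), the average over $\Sigma_t$ of the last term of \eqref{trace} tends to zero. Hence
\[
(\log\mathcal A)'(t)\longrightarrow-\big(2\operatorname{tr}S_\infty-2\langle S_\infty\omega,\omega\rangle\big)=-\frac q{\tau_*-t}.
\]
The proposition follows by dominated convergence.
\end{proof}

\section{Proofs of the main results}

\begin{proposition}\label{infinite}
If $j$ is large, every Ricci flow starting in $\cU_j$ has an infinite chain.
\end{proposition}

\begin{proof}
Otherwise there is a degenerating sequence of kind (a) whose chains cannot be extended. By Lemma \ref{ricci}, eventually $\sigma^+=\sigma$ and $P(\cdot,\sigma)\le A/3$. In the normalized flow consider the pair $(\sigma,\tau_*-\sigma)$. As new base points take points of $B(x_i,2\delta)$ where $|\Rm_{g(\sigma)}|$ is maximal.

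By Proposition \ref{limitX}, the metrics $(\tau_*-\sigma)^{-1}g(\sigma)$ converge to $X$. By Lemma \ref{bubble}(a), their rescalings by the curvature at the new base points converge to $Y$. So this pair is eventually a stage. The base points move by $O(\eps_i)$. For small $\delta$ we have $|\tau_*-1|\le\sigma/10$, which gives the condition on $\tau_{k+1}/\tau_k$ in \eqref{chain}. Finally, Proposition \ref{rate} gives
\[
\Big(\frac{\eps_i^{k+1}}{\eps_i^k}\Big)^2\longrightarrow\frac{(1-\sigma/\tau_*)^q}{\tau_*-\sigma}.
\]
As $\delta\to0$ the right-hand side tends to $(1-\sigma)^{q-1}$. Since $q-1=1-1/\sqrt2>\frac14$, for small $\delta$ it is less than $(1-\sigma)^{1/4}$. Thus all of \eqref{chain} holds and the chains do extend, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cU=\cU_j$, with $j$ as in Proposition \ref{infinite}. For $g_0\in\cU$ the solution is smooth on $[0,T)$, where $T=\lim t_k<\infty$, and $T-t_k$ is comparable to $\tau_k$. By \eqref{chain},
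\[
(T-t_k)\sup_M|\Rm_{g(t_k)}|\ge\tfrac12(\eps_1^k)^{-2}\longrightarrow\infty .
\]
So $T$ is the maximal time and the singularity is Type-II.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainbis}]
Any sequence of times tending to $T$ lies in intervals $[t_k,t_{k+1}]$ with $k\to\infty$. These give a degenerating sequence of kind (b). By Lemma \ref{decay}, the curvature of the normalized flow is maximal at distance $O(\eps_i)$ from one of the points $x_i$, and the maximum is $\max_i\eps_i(t)^{-2}$. Statement (i) now follows from Proposition \ref{limitX}, and (ii) from Lemma \ref{bubble}(a).

For (iii), let $\ell_i(t)=\tau_k\,\eps_i((t-t_k)/\tau_k)^2$, for $t\in[t_k,t_{k+1}]$, be the square of the curvature scale of the $i$-th bubble in the original flow. Propositions \ref{limitX} and \ref{rate} apply to every subsequence, and they give
\[
\log\frac{\ell_i(t)}{\ell_i(t_k)}=q\log\frac{T-t}{T-t_k}+o(1)\qquad\text{as }k\to\infty .
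\]
The quantity $\log((T-t_k)/(T-t_{k+1}))$ is bounded below by a positive constant. Summing over $k$, we obtain $\log\ell_i(t)=(q+o(1))\log(T-t)$. Since $\sup_M|\Rm_{g(t)}|=\max_i\ell_i(t)^{-1}$, this proves (iii).
\end{proof}

\section{Some applications}

\subsection{The del Pezzo surface of degree one.}

\begin{proof}[Proof of Corollary \ref{delpezzo}]
The inversion $[1:z]\mapsto z/|z|^2$ extends to a U(2)-equivariant, orientation-reversing diffeomorphism from $\CP^2\setminus\{[1:0:0]\}$ to $F$. So $X$ is diffeomorphic to the complement of one point in $\CP^2/\Gamma$. This is a del Pezzo orbifold with $K^2=1$. It has a point of type $A_8$ at $[1:0:0]$, and two points of type \eqref{cone}, which correspond to $p_1$ and $p_2$. By \cite{HP10} it has a $\mathbb Q$-Gorenstein smoothing. The smooth fibre is a del Pezzo surface of degree one, which is diffeomorphic to $\CP^2\#8\overline{\CP}{}^2$. It is obtained by replacing each singular point with its Milnor fibre, and the Milnor fibre at $p_i$ is $Y$. Hence, with the opposite orientation, it belongs to $\cM$. The statements of the theorems do not depend on the orientation, and connected sums can be performed away from $Z$.
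\end{proof}

\subsection{Generic singularities.}
It has been conjectured that for an open dense set of initial metrics on a closed four-manifold, every region of high curvature is close to a region of a stable shrinking or steady soliton; see \cite{NO25,KO26}. Our results are consistent with this conjecture, but they constrain the list of models.

\begin{corollary}
Let $M\in\cM$. Every dense set of metrics on $M$ contains a metric whose Ricci flow has a Type-II first singularity, with the singular orbifold $X$ as its limit at the parabolic scale and the Ricci-flat space $Y$ as a singularity model.
\end{corollary}

\begin{proof}
Every dense set meets $\cU$.
\end{proof}

\begin{remark}
The argument needs $M$ to contain $Z$, and it is specific to dimension four. It says nothing about whether Type-II singularities can be stable on $S^4$.
\end{remark}

\begin{thebibliography}{CGH00}

\bibitem[And90]{And90} M. T. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).

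\bibitem[AIK15]{AIK15} S. B. Angenent, J. Isenberg and D. Knopf, \emph{Degenerate neckpinches in Ricci flow}, J. Reine Angew. Math. 709 (2015).

\bibitem[App23]{App23} A. Appleton, \emph{Eguchi--Hanson singularities in U(2)-invariant Ricci flow}, Peking Math. J. 6 (2023).

\bibitem[Ban90]{Ban90} S. Bando, \emph{Bubbling out of Einstein manifolds}, Tohoku Math. J. 42 (1990).

\bibitem[BKN89]{BKN89} S. Bando, A. Kasue and H. Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. 97 (1989).

\bibitem[Biq13]{Biq13} O. Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein. I}, Invent. Math. 192 (2013).

\bibitem[BK17]{BK17} S. Brendle and N. Kapouleas, \emph{Gluing Eguchi--Hanson metrics and a question of Page}, Comm. Pure Appl. Math. 70 (2017).

\bibitem[CGH00]{CGH00} D. Calderbank, P. Gauduchon and M. Herzlich, \emph{Refined Kato inequalities and conformal weights in Riemannian geometry}, J. Funct. Anal. 173 (2000).

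\bibitem[CHI04]{CHI04} H.-D. Cao, R. S. Hamilton and T. Ilmanen, \emph{Gaussian densities and stability for some Ricci solitons}, arXiv:math/0404165.

\bibitem[CTY11]{CTY11} A. Chau, L.-F. Tam and C. Yu, \emph{Pseudolocality for the Ricci flow and applications}, Canad. J. Math. 63 (2011).

\bibitem[CC96]{CC96} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).

\bibitem[CN15]{CN15} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).

\bibitem[CZ06]{CZ06} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).

\bibitem[Cho02]{Cho02} B. Chow, \emph{A survey of Hamilton's program for the Ricci flow on 3-manifolds}, arXiv:math/0211266.

\bibitem[Col97]{Col97} T. H. Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. 145 (1997).

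\bibitem[DO24]{DO24} A. Deruelle and T. Ozuch, \emph{Orbifold singularity formation along ancient and immortal Ricci flows}, arXiv:2410.16075.

\bibitem[DG20]{DG20} F. Di Giovanni, \emph{Ricci flow of warped Berger metrics on $\R^4$}, Calc. Var. Partial Differential Equations 59 (2020).

\bibitem[EMT11]{EMT11} J. Enders, R. M\"uller and P. M. Topping, \emph{On Type-I singularities in Ricci flow}, Comm. Anal. Geom. 19 (2011).

\bibitem[FIK03]{FIK03} M. Feldman, T. Ilmanen and D. Knopf, \emph{Rotationally symmetric shrinking and expanding gradient K\"ahler--Ricci solitons}, J. Differential Geom. 65 (2003).

\bibitem[GZ08]{GZ08} H.-L. Gu and X.-P. Zhu, \emph{The existence of Type II singularities for the Ricci flow on $S^{n+1}$}, Comm. Anal. Geom. 16 (2008).

\bibitem[HP10]{HP10} P. Hacking and Y. Prokhorov, \emph{Smoothable del Pezzo surfaces with quotient singularities}, Compos. Math. 146 (2010).

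\bibitem[Ham86]{Ham86} R. S. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986).

\bibitem[Ham95]{Ham95} R. S. Hamilton, \emph{The formation of singularities in the Ricci flow}, Surveys in Differential Geometry II, International Press, 1995.

\bibitem[KO26]{KO26} D. Kim and T. Ozuch, \emph{Blowdowns along Ricci flow in dimension four}, arXiv:2611.00139.

\bibitem[Kro89]{Kro89} P. B. Kronheimer, \emph{A Torelli-type theorem for gravitational instantons}, J. Differential Geom. 29 (1989).

\bibitem[LTZ24]{LTZ24} Y. Li, G. Tian and X. Zhu, \emph{Singular limits of K\"ahler--Ricci flow on Fano $G$-manifolds}, Amer. J. Math. 146 (2024).

\bibitem[LW20]{LW20} Y. Li and B. Wang, \emph{Heat kernel on Ricci shrinkers}, Calc. Var. Partial Differential Equations 59 (2020).

\bibitem[Lu10]{Lu10} P. Lu, \emph{A local curvature bound in Ricci flow}, Geom. Topol. 14 (2010).

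\bibitem[MW93]{MW93} M. J. Micallef and J. G. Wolfson, \emph{The second variation of area of minimal surfaces in four-manifolds}, Math. Ann. 295 (1993).

\bibitem[Nab10]{Nab10} A. Naber, \emph{Noncompact shrinking four solitons with nonnegative curvature}, J. Reine Angew. Math. 645 (2010).

\bibitem[NO25]{NO25} K. Naff and T. Ozuch, \emph{Linear stability of the blowdown Ricci shrinker in 4D}, preprint, 2025.

\bibitem[Per02]{Per02} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[Ses05]{Ses05} N. \v{S}e\v{s}um, \emph{Curvature tensor under the Ricci flow}, Amer. J. Math. 127 (2005).

\bibitem[Sto24]{Sto24} M. Stolarski, \emph{Curvature blow-up in doubly-warped product metrics evolving by Ricci flow}, Mem. Amer. Math. Soc. 295 (2024).

\bibitem[Suv12]{Suv12} I. \c{S}uvaina, \emph{ALE Ricci-flat K\"ahler metrics and deformations of quotient surface singularities}, Ann. Global Anal. Geom. 41 (2012).

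\bibitem[Wri12]{Wri12} E. P. Wright, \emph{Quotients of gravitational instantons}, Ann. Global Anal. Geom. 41 (2012).

\end{thebibliography}

\end{document}
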